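\documentclass[twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\BPb}{\overline{BP}}
\newcommand{\To}{\longrightarrow}
\newcommand{\toda}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}

\begin{document}

\title[Toda brackets and rigidity]{Toda brackets and rigidity for the $E(n)$-local stable homotopy category}
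\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the triangulated structure of the $E(n)$-local stable homotopy category at a prime $p$
determines the underlying homotopy theory whenever $n\geq p-1$. In particular this category is rigid at
every height $n\geq1$ for $p=2$.
\end{abstract}
\maketitle
\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section*{Introduction}

The Toda brackets of a ring spectrum $R$ can be read off from the triangulated category of $R$-modules.
Baues and Muro \cite{bm} established the laws of triple brackets, and one of them, $a\eta\in\toda{2,a,2}$,
shows that brackets see part of the action of the sphere on $R$. One would like to know when the triangulated
category sees all of $R$. For the sphere itself it does, by Schwede's rigidity theorem \cite{s07}.
For the chromatic localizations $L_nS$ the answer depends on the prime. Roitzheim \cite{roi} proved rigidity
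for $n=1$ and $p=2$, whereas exotic algebraic models exist when $p$ is large compared to $n$ \cite{fra,pp}.
As far as we know, rigidity has not been established before in any case with $n\geq2$.

We prove that the $E(n)$-local stable homotopy category is rigid for all $n\geq p-1$ (Theorem \ref{main1}).
This settles all heights at the prime $2$, and all but finitely many heights at each odd prime. The main step
is a dichotomy which holds at every prime: for $n\geq 2$, a model is either the standard one or is invisible
to $K(1)$ (Theorem \ref{main2}). Toda brackets exclude the second possibility when $n\geq p-1$.

The proofs in \cite{s07} and \cite{roi} work through the homotopy groups, by induction on the stem in the
first case and from a complete knowledge of $\pi_*L_1S$ in the second. Neither route is open for $L_nS$.
We follow instead the Brown--Peterson spectrum into the unknown model. A counting argument shows that its cells
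are attached there in the usual way as soon as the first one is, and this is enough to recover the model.

Section \ref{statements} gives the precise statements and compares them with earlier work. The proofs occupy
the remaining sections.

\section{Models and their rigidity}\label{statements}

Fix a prime $p$ and an integer $n\geq1$, and put $q=2p-2$. All spectra are $p$-local, and $S$ is the $p$-local
sphere. Let $E=E(n)$ be the Johnson--Wilson spectrum, $L_n$ the localization with respect to $E$, and $L=L_nS$.
We write $\Sp_n$ for the $\infty$-category of $E$-local spectra. Its homotopy category $\Ho\Sp_n$ is the
\emph{$E(n)$-local stable homotopy category}.

\begin{defn}\label{model}
A \emph{model} of $\Ho\Sp_n$ is a presentable stable $\infty$-category $\C$ together with an exact equivalence
of triangulated categories
$$\Phi\colon\Ho\Sp_n\To\Ho\C.$$
We put $X=\Phi L$ and denote by $R$ the endomorphism ring spectrum of $X$. The model is \emph{standard} if
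the unit $S\to R$ is an $E$-localization. We call $\Ho\Sp_n$ \emph{rigid} if all its models are standard.
\end{defn}

No compatibility with smash products is assumed. The object $X$ is a compact generator, so $\C$ is equivalent
to the $\infty$-category of $R$-modules, see \cite{ss} and \cite[Theorem 7.1.2.1]{ha}. The equivalence $\Phi$
identifies $\pi_*R$ with $\pi_*L$ as a ring with Toda brackets. If the model is standard, then the functor
$$\Sp_n\To\C\colon Z\mapsto Z\wedge X$$
is an equivalence of $\infty$-categories.

\begin{thm}\label{main1}
If $n\geq p-1$, then the $E(n)$-local stable homotopy category at the prime $p$ is rigid.
\end{thm}

The case $n=1$, where necessarily $p=2$, is Roitzheim's theorem \cite{roi}. For $n\geq2$ the result is
obtained by combining Theorem \ref{standard} with Propositions \ref{two} and \ref{odd}.

\begin{rem}
Franke \cite{fra} proposed algebraic models at large primes, and his program was completed by Patchkoria and
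Pstr\k{a}gowski \cite{pp}. Their results give an exact equivalence between $\Ho\Sp_n$ and an algebraic
triangulated category when $2p-2\geq n^2+n+3$. Some hypothesis relating $n$ and $p$ is therefore necessary in
Theorem \ref{main1}. We do not decide the cases with $n<p-1$ and $2p-2<n^2+n+3$. For the $K(1)$-local category
at $p=2$ see Ishak \cite{ish}, and for a tensor-triangular form of the problem see \cite{brw}.
\end{rem}

The next result holds at all primes, and so also restricts the models in the undecided range.

\begin{thm}\label{main2}
Let $n\geq2$ and let $p$ be any prime. A model of $\Ho\Sp_n$ is standard if and only if $K(1)_*R\neq0$.
\end{thm}

Since $K(1)_*L\neq0$, this is a consequence of Proposition \ref{acyclic} and Theorem \ref{standard}.

\begin{rem}
The condition $K(1)_*R\neq 0$ will be tested on the action of the first Hopf map, $\eta$ or $\alpha_1$, on $X$.
The idea of reducing rigidity to this action is due to Schwede \cite{s01,s07}, and it appears at height one in
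\cite{roi}. Schwede also saw that the action is forced by the order of the identity of $S/2$ for $p=2$, and by a
$p$-fold construction on $\beta_1$ for $p$ odd. We use his argument for $p=2$. For $p$ odd we give a different
one, based on Ravenel's detection of $\beta_{p/p}$ by a cyclic group \cite{r78}. Our treatment of $BP$ is
inspired by the Hattori--Stong theorem and by Priddy's cellular construction \cite{pri}.
\end{rem}

In terms of ring spectra Theorem \ref{main1} reads as follows.

\begin{cor}
Let $n\geq p-1$.
\begin{enumerate}
\item If $R$ is a ring spectrum and there is an exact equivalence between the homotopy categories of
$L_nS$-modules and of $R$-modules which sends $L_nS$ to $R$, then $R\simeq L_nS$ as ring spectra.
\item $\Ho\Sp_n$ is not equivalent, as a triangulated category, to the derived category of a differential
graded ring.
\end{enumerate}
\end{cor}

\begin{proof}
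In (1) the unit $S\to R$ is an $E$-localization, hence it extends to an equivalence of ring spectra. In (2) the
endomorphism spectrum of $X$ would be an $H\Z$-module, hence $K(1)$-acyclic, and $L$ is not.
\end{proof}

\section{Comodules}

We collect here the chromatic algebra that is needed. Put
$$A=BP_*,\qquad \Gamma=BP_*BP,\qquad \Lambda=E_*E,$$
and let $v_0=p$ and $I_k=(v_0,\dots,v_{k-1})$. We abbreviate $\Ext^s_\Gamma(A,V)$ to $\Ext^s_\Gamma(V)$, and
likewise for $\Lambda$. Thus $\Ext^0$ is the group of primitive elements. A second superscript indicates the
internal degree. The following facts are known.

\begin{itemize}
\item[(C1)] $\Ext^0_\Gamma(A/p)=\F_p[v_1]$. The primitives of $E_*$ are $\Z_{(p)}$, in degree $0$. For
$1\leq k\leq n$ the primitives of $E_*/I_k$ in degree $|v_k|$ are $\F_p\cdot v_k$. See \cite[4.3]{r86} and
\cite{hst}.
\item[(C2)] The functor $E_*\otimes_A-$ from $\Gamma$-comodules to $\Lambda$-comodules is exact. It kills a
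comodule if and only if every element is annihilated by a power of $I_{n+1}$. See \cite{hst}.
\item[(C3)] If $v_k$ acts bijectively on a $\Gamma$-comodule $V$ and $k\leq n$, then
$\Ext^*_\Gamma(V)\cong\Ext^*_\Lambda(E_*\otimes_AV)$. See \cite[Theorem 3.1]{hsa}.
\item[(C4)] The localization $L_n$ is smashing, and if $J$ is the fiber of $L\to E$ then $J^{\wedge N}\to L$ is
null for some $N$. Hence for any $E$-local spectrum $W$ the Adams spectral sequence
$\Ext^*_\Lambda(E_*W)\Rightarrow\pi_*W$ converges, with finite filtration. This is due to Hopkins and Ravenel,
see \cite[Chapter 8]{r92} and \cite[\S5]{hsa}.
\end{itemize}

An endomorphism is \emph{locally nilpotent} if each element is killed by one of its powers.

\begin{lem}\label{prim}
A nonzero $\Gamma$-comodule has a nonzero primitive. A homogeneous endomorphism $f$ of a $\Gamma$-comodule
which kills all primitives is locally nilpotent.
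\end{lem}

\begin{proof}
An element $x$ is primitive if and only if it is killed by all Quillen operations $r_I$, $I\neq0$. These lower
the degree. The coaction on $x$ is a finite sum, so $x$ is killed by every operation which lowers the degree
sufficiently. Hence there is an $\ell$ such that all composites of $\ell$ of the $r_I$ kill $x$. If $x\neq0$, a
longest composite which does not kill $x$ produces a nonzero primitive. We show that $f^\ell x=0$ by induction on
$\ell$. We have $r_If^{\ell-1}x=f^{\ell-1}r_Ix=0$, so $f^{\ell-1}x$ is primitive and is killed by $f$.
\end{proof}

Let $Q^k=A/(v_0^\infty,\dots,v_{k-1}^\infty)$. There are exact sequences of comodules
\begin{equation}\label{chrom}
0\To Q^k\To v_k^{-1}Q^k\To Q^{k+1}\To0,
\end{equation}
and $E_*\otimes_AQ^{n+1}=0$.

\begin{lem}\label{depth}
If $V$ is a $\Gamma$-comodule which is free over $A$, then the map
$\Ext^s_\Gamma(V)\to\Ext^s_\Lambda(E_*\otimes_AV)$ is bijective for $s<n$.
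\end{lem}

\begin{proof}
We claim that the corresponding map for $V\otimes_AQ^k$ is bijective for $s<n-k$ and injective for $s=n-k$.
This is vacuous for $k=n+1$. It follows for smaller $k$ by descending induction from (\ref{chrom}), (C3) and the
five lemma.
\end{proof}

\begin{lem}\label{top}
Let $M$ be a $\Lambda$-comodule isomorphic to $E_*BP$.
\begin{enumerate}
\item $\Ext^s_\Lambda(M)=0$ for $s\neq0,n$.
\item Let $\theta$ be an endomorphism of $M$ of degree $|v_n|$, and suppose that $\theta-cv_n$ is locally
nilpotent on $M/I_nM$ for some $c\in\Z_{(p)}$. Then $\theta$ is locally nilpotent on $\Ext^n_\Lambda(M)$.
\end{enumerate}
\end{lem}

\begin{proof}
We identify $M$ with $E_*\otimes_A\Gamma$. The sequences (\ref{chrom}) give a resolution of $M$ by the comodules
$M\otimes_Av_k^{-1}Q^k$, $0\leq k\leq n$, on which $\theta$ acts. For any $\Gamma$-comodule $V$ the group
$\Ext^*_\Gamma(\Gamma\otimes_AV)$ is naturally $V$, concentrated in cohomological degree $0$. By (C3),
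$\Ext^*_\Lambda(M)$ is therefore the cohomology of
$$v_0^{-1}Q^0\To v_1^{-1}Q^1\To\cdots\To v_n^{-1}Q^n.$$
This proves (1), and shows that $\Ext^n_\Lambda(M)=v_n^{-1}Q^n/Q^n$.

Represent a class in this group by a primitive $x\in M\otimes_Av_n^{-1}Q^n$, corresponding to
$y\in v_n^{-1}Q^n$. The element $y$ lies in the subcomodule annihilated by some power of $I_n$, and
multiplication by $v_n^{p^j}$ is a comodule endomorphism of it for large $j$. By naturality $v_n^{p^j}x$ is the
primitive corresponding to $v_n^{p^j}y$. This lies in $Q^n$ for large $j$, so $v_n^{p^j}x$ represents zero.

As a module, $M\otimes_Av_n^{-1}Q^n$ is a union of iterated extensions of shifts of $M/I_nM$, compatibly with
$\theta$. Hence $p$ and $\theta-cv_n$ are locally nilpotent on it. The binomial formula gives
$\theta^{p^j}x=c^{p^j}v_n^{p^j}x$ for large $j$, and (2) follows.
\end{proof}

\section{The homology theory of a model}

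From now on we fix a model $(\C,\Phi)$. It is $p$-local, because $\pi_0R\cong\pi_0L$. We compare it with $\Sp_n$
by means of the functor
$$G\colon\Ho\Sp\To\Ho\Sp_n,\qquad GZ=\Phi^{-1}(Z\wedge X).$$
It is exact, it preserves sums, and $GS=L$. Since $X$ is compact, there is a natural isomorphism
\begin{equation}\label{gr}
\pi_*GZ\cong\pi_*(Z\wedge R).
\end{equation}
Under it the map $\pi_*Z\to\pi_*GZ$ given by applying $G$ is induced by the unit of $R$. We put
$$H(Z)=E_*(GZ).$$
This is a homology theory with values in $\Lambda$-comodules, and $H(S)=E_*$. The image of $1\in H(S)$ under
maps from spheres defines a natural homomorphism
$$h\colon\pi_*Z\To\Ext^0_\Lambda(H(Z)).$$

Suppose that $Z$ is bounded below and that the dimensions of its cells all have the same parity. By induction
over the skeleta, $H(Z)$ is then a free $E_*$-module concentrated in degrees of that parity, and the skeleta
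give direct summands of this module.

Our main object of study is
$$M=H(BP).$$
It is a $\Lambda$-comodule, and we write the action of $E_*$ on the left. If $Y$ is a spectrum representing $H$,
then $M=BP_*Y$, so $M$ is also a $\Gamma$-comodule. We write the action of $A$ on the right. Elements of $A$ and
operations in $BP^*BP$ act on $M$ by applying $H$ to self-maps of $BP$, hence by $\Lambda$-comodule
endomorphisms. The unit of $BP$ gives an inclusion of $\Lambda$-comodules $E_*\to M$, $e\mapsto e\cdot1$. The map
$h\colon A\to M$ is a map of $\Gamma$-comodules, and $h(a)=1\cdot a$.

\begin{lem}\label{extgamma}
$\Ext^0_\Gamma(M)=E_*\cdot1$, and $\Ext^s_\Gamma(M)=0$ for $s>0$.
\end{lem}

\begin{proof}
Let $\BPb$ be the cofiber of $S\to BP$. The groups in question are the cohomology of the complex with terms
$H(BP\wedge\BPb^{\wedge s})$. All spectra in the cofiber sequences
$$\BPb^{\wedge s}\To BP\wedge\BPb^{\wedge s}\To\BPb^{\wedge(s+1)}$$
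have even cells, so $H$ takes these to short exact sequences. Hence the complex is a resolution of $H(S)$.
\end{proof}

Let $\tilde v\in\pi_q(S/p)$ be an element with Hurewicz image $v_1\in A/p$. Its projection to the top cell is
$\eta$ for $p=2$, and a generator $\alpha_1$ of $\pi_{q-1}S$ for $p$ odd. The element
$h(\tilde v)\in H(S/p)=E_*/p$ is primitive, so (C1) allows the following definition.

\begin{defn}\label{hopf}
The \emph{Hopf coefficient} of the model is the element $c\in\F_p$ with $h(\tilde v)=c\,v_1$.
\end{defn}

By naturality of $h$ along $S/p\to BP/p$ we have
\begin{equation}\label{v1}
1\cdot v_1=c\,v_1\cdot1\quad\text{in }M/p.
\end{equation}

\begin{prop}\label{acyclic}
If $c=0$, then $K(1)_*R=0$.
\end{prop}

\begin{proof}
By Lemma \ref{extgamma} the $\Gamma$-primitives of $M/p$ are $(E_*/p)\cdot1$. Right multiplication by $v_1$ is a
$\Gamma$-comodule endomorphism of $M/p$, and it kills the primitives by (\ref{v1}). It is locally nilpotent by
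Lemma \ref{prim}. Thus $H(v_1^{-1}BP/p)=0$, and the $E$-local spectrum $G(v_1^{-1}BP/p)$ vanishes. By (\ref{gr})
we get $(v_1^{-1}BP/p)\wedge R=0$, and so $K(1)\wedge R=0$.
\end{proof}

\section{The Brown--Peterson spectrum in a model}

Throughout this section $n\geq2$ and $c\neq0$. We first determine $M$ as a $\Lambda$-comodule, and then compare
the two actions of the elements $v_k$ on it.

\begin{lem}\label{hs}
The map $h\colon A\to\Ext^0_\Lambda(M)$ is bijective.
\end{lem}

\begin{proof}
The rationalization of $BP$ is a sum of rational spheres, and the primitives of $E_*\otimes\Q$ are $\Q$, in degree
$0$. So $h$ is a rational isomorphism. Since $A$ and $M$ are torsion free, it remains to show that $A/p\to M/p$ is
injective. The kernel is a $\Gamma$-subcomodule of $A/p$. If it were nonzero, it would contain some $v_1^j$ by
Lemma \ref{prim} and (C1). But the left and right actions commute, so (\ref{v1}) gives
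$1\cdot v_1^j=c^jv_1^j\cdot1$, which is nonzero in $M/p$.
\end{proof}

\begin{prop}\label{count}
There is an isomorphism of $\Lambda$-comodules $M\cong E_*BP$.
\end{prop}

\begin{proof}
Choose a cell structure on $BP$ with even cells only. Let $BP^k$ be the $2k$-skeleton, $M^k=H(BP^k)$, and
$C_k=H_{2k}(BP;\Z_{(p)})$. We construct compatible isomorphisms $M^k\cong E_*BP^k$, starting with $M^0=E_*$.
Let $k\geq1$. The extension of comodules
$$0\To M^{k-1}\To M^k\To\Sigma^{2k}E_*\otimes C_k\To0$$
is classified by its connecting homomorphism
$$\partial\colon C_k\To\Ext^{1,2k}_\Lambda(M^{k-1}).$$

The kernel of $\partial$ is the image of $\Ext_\Lambda^{0,2k}(M^k)$ in $C_k$. The quotient $M/M^k$ is a union of
iterated extensions of comodules $\Sigma^{2j}E_*$ with $j>k$, so it has no primitives in degree $2k$. By Lemma
\ref{hs} it follows that $\Ext_\Lambda^{0,2k}(M^k)=h(A_{2k})$. Each element of $A_{2k}$ is represented by a map
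$S^{2k}\to BP^k$. By naturality of $h$, the kernel of $\partial$ is therefore the image of the ordinary Hurewicz
map $A_{2k}\to C_k$. This is a subgroup of finite index which does not depend on the model.

The same applies to the model $(\Sp_n,\mathrm{id})$, where $H=E_*$ and $c=1$. Thus the connecting homomorphism
$$\partial_0\colon C_k\To\Ext^{1,2k}_\Lambda(E_*BP^{k-1})$$
has the same kernel as $\partial$. Moreover $\partial_0$ is surjective. Indeed, since $n\geq2$, Lemma \ref{depth}
gives $\Ext^{1,2k}_\Lambda(E_*BP^k)=\Ext^{1,2k}_\Gamma(BP_*BP^k)$. This group is zero, because
$\Ext^1_\Gamma(\Gamma)=0$ and $\Gamma/BP_*BP^k$ vanishes in degrees $\leq2k$.

We use the isomorphism $M^{k-1}\cong E_*BP^{k-1}$ to identify the targets of $\partial$ and $\partial_0$. They are
then maps to one finite group, with equal kernels, and $\partial_0$ is onto. By counting, $\partial$ is onto as
well. Two surjections from a finitely generated free $\Z_{(p)}$-module to a finite module differ by an automorphism
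of the source, since each is the sum of a projective cover and a zero map. Hence the two extensions are
isomorphic, by an isomorphism which extends the given one on $M^{k-1}$.
\end{proof}

This isomorphism need not respect the right action of $A$. We recover enough of that action in the next two
lemmas.

\begin{lem}\label{regular}
The sequence $v_0,\dots,v_n$ is regular for the right action on $M$, and $M/MI_{n+1}=0$. For each
$1\leq k\leq n$ there is a unit $c_k\in\Z_{(p)}$ such that the operator
$$a_k(x)=x\cdot v_k-c_kv_k\cdot x$$
is locally nilpotent on $M/MI_k$.
\end{lem}

\begin{proof}
The quotient $M_k=M/MI_k$ is a comodule for both $\Gamma$ and $\Lambda$. We prove the following statements by
induction, the first for $k\leq n+1$ and the second for $k\leq n$.
\begin{itemize}
\item[(a$_k$)] The map $e\mapsto e\cdot1$ induces an isomorphism $E_*/I_k\cong\Ext^0_\Gamma(M_k)$, and
$\Ext^s_\Gamma(M_k)=0$ for $s>0$.
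\item[(b$_k$)] The map $h$ induces an injection $A/I_k\to\Ext^0_\Lambda(M_k)$. If $k<n$ this is a bijection, and
$\Ext^s_\Lambda(M_k)=0$ for $0<s<n-k$.
\end{itemize}
For $k=0$ they follow from Lemmas \ref{extgamma}, \ref{hs} and \ref{top}, together with Proposition \ref{count}.

Assume both statements for some $k\leq n$. Right multiplication by $v_k$ is an endomorphism of $M_k$ for both
coactions, because $v_k$ is primitive modulo $I_k$. So $1\cdot v_k\in M_k$ is primitive for both. By (a$_k$) it
comes from a $\Lambda$-primitive of $E_*/I_k$. By (C1) it equals $c_kv_k\cdot1$ for some $c_k\in\Z_{(p)}$, where we
take $c_0=1$. It is nonzero by (b$_k$), so $c_k$ is a unit.

Thus right multiplication by $v_k$ acts on the $\Gamma$-primitives $E_*/I_k$ as $c_kv_k$. Lemma \ref{prim} shows
that it is injective on $M_k$, and that $a_k$ is locally nilpotent. The long exact sequences of
$$0\To M_k\stackrel{\cdot v_k}\To M_k\To M_{k+1}\To0$$
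give (a$_{k+1}$) and, if $k<n$, also (b$_{k+1}$). Finally $E_*/I_{n+1}=0$, so $M_{n+1}$ has no
$\Gamma$-primitives and vanishes.
\end{proof}

\begin{lem}\label{leftright}
The operator $a_n$ is locally nilpotent on the left quotient $M/I_nM$.
\end{lem}

\begin{proof}
Put $\bar M=M/I_nM$. We show by induction on $1\leq k\leq n$ that $\bar M[a_k^{-1}]=0$. Form the Koszul complex of
$M$ with respect to the right action of $v_0,\dots,v_{k-1}$ and the left action of $v_0,\dots,v_{n-1}$. Each of the
two sequences is regular on $M$. So this complex is quasi-isomorphic to the left Koszul complex of $M/MI_k$, and also
to the right Koszul complex of $\bar M$. The former becomes acyclic when $a_k$ is inverted, by Lemma \ref{regular}.
Hence no nonzero element of $\bar M[a_k^{-1}]$ is killed by the right action of $I_k$.

On the other hand $p$ acts as zero on $\bar M$, and for $1\leq i<k$ the right action of $v_i$ on $\bar M$ equals
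$a_i$, which is locally nilpotent by induction. A nonzero module on which finitely many commuting operators are
locally nilpotent has a nonzero element killed by all of them. Therefore $\bar M[a_k^{-1}]=0$.
\end{proof}

\section{The endomorphism ring spectrum}

We can now identify $R$.

\begin{thm}\label{standard}
If $n\geq2$, then every model of $\Ho\Sp_n$ with nonzero Hopf coefficient is standard.
\end{thm}

\begin{proof}
We first show that $S\to R$ is an $E$-equivalence. Consider the Adams spectral sequence
$$\Ext^*_\Lambda(M)\Longrightarrow\pi_*G(BP)=\pi_*(BP\wedge R).$$
It is a spectral sequence of right $A$-modules. By Proposition \ref{count} and Lemma \ref{top} it is concentrated on
the lines $s=0$ and $s=n$. By Lemma \ref{leftright} and Lemma \ref{top} (2), the right action of $v_n$ is locally
nilpotent on the line $s=n$. The composite
$$A\To\pi_*(BP\wedge R)\To\Ext^0_\Lambda(M)$$
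is $h$, which is bijective by Lemma \ref{hs}. Hence the first map is bijective after inverting $v_n$. So $S\to R$ is
a $v_n^{-1}BP$-equivalence, and in particular an $E$-equivalence.

Next we show that $P=BP\wedge R$ is $E$-local. Lemma \ref{regular} gives $H(BP/I_{n+1})=0$, so $G(BP/I_{n+1})=0$,
and $P/(v_0,\dots,v_n)=0$ by (\ref{gr}). Here quotients and localizations are formed in $MU$-modules. The total fiber
of the cube of localizations
$$P[v_{i_1}^{-1},\dots,v_{i_r}^{-1}],\qquad \{i_1,\dots,i_r\}\subset\{0,\dots,n\},$$
lies in the localizing subcategory generated by $P/(v_0,\dots,v_n)$, so it vanishes. Thus $P$ is a finite limit of
the terms with $r\geq1$. Each of them is a module over some $v_i^{-1}BP$ with $i\leq n$, and hence is $E$-local.

Finally we show that $R$ is $E$-local. Let $F$ be the fiber of $S\to BP$, and put $W_s=G(F^{\wedge s})$. The cells
of $F^{\wedge s}$ have dimensions of the parity of $s$. So $E_*W_s$ is a free $E_*$-module concentrated in that
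parity, and the map $W_{s+1}\to W_s$ is zero in $E$-homology. By the universal coefficient theorem the composite
$W_{s+1}\to W_s\to E\wedge W_s$ is null, which means that $W_{s+1}\to W_s$ lifts to $J\wedge W_s$. It follows that
$W_N\to W_0$ factors through $J^{\wedge N}\wedge W_0\to W_0$. This is null for large $N$ by (C4).

Applying $\Phi$ and then $\map(X,-)$, we find that $F^{\wedge N}\wedge R\to R$ is null. So $R$ is a retract of the
cofiber of this map. The cofiber has a finite filtration with layers $F^{\wedge s}\wedge P$, $0\leq s<N$, and these
are $E$-local because $L_n$ is smashing. Hence $R$ is $E$-local, and $S\to R$ is an $E$-localization.
\end{proof}

\section{The first Hopf map}

It remains to show that the Hopf coefficient cannot vanish if $n\geq p-1$. At the prime $2$ we use the identity
behind the law (T6) of \cite{bm}. If $i$ and $\pi$ denote the inclusion of the bottom cell of $S/2$ and the
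projection to the top cell, then
\begin{equation}\label{t6}
2\cdot\mathrm{id}_{S/2}=i\eta\pi.
\end{equation}

\begin{prop}\label{two}
If $p=2$ and $n\geq2$, then every model has $c\neq0$.
\end{prop}

\begin{proof}
Since $G$ is exact, we can identify $G(S/2)$ with $L/2$ so that $Gi=i$ and $G\pi=\pi$. Applying $G$ to (\ref{t6})
gives $i\,(G\eta-\eta)\,\pi=0$. Hence $i(G\eta-\eta)=2y$ for some $y\in\pi_1(L/2)$. The element $a=\pi y\in\pi_0L$
satisfies $2a=0$, and $2y=i\eta a$ by (\ref{t6}). Thus
$$G\eta=\eta+\eta a+2b$$
for some $b\in\pi_1L$.

Consider the invariant $e\colon\pi_1L\to\Ext^{1,2}_\Lambda(E_*)$. By Lemma \ref{depth} the target is $\Z/2$,
generated by $e(\eta)$. The torsion element $a$ has zero Hurewicz image in $E_*$, so $e(\eta a)=0$. Therefore
$e(G\eta)\neq0$. But $G\eta=\pi\circ G\tilde v$, so $e(G\eta)$ is the image of $h(\tilde v)$ under the connecting
homomorphism of $0\to E_*\to E_*\to E_*/2\to0$. Hence $h(\tilde v)\neq0$.
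\end{proof}

For the rest of the paper $p$ is odd and $n\geq p-1$. Let $\EE$ be the Morava $E$-theory of the Honda formal group of
height $p-1$ over $\F_{p^{p-1}}$, let $\mathfrak m$ be the maximal ideal of $\EE_0$, and let $\GG$ be the extended
Morava stabilizer group. The spectrum $\EE$ is $E$-local. Fix a subgroup $C\subset\GG$ of order $p$ with generator
$g$, and a generator $b\in H^2(C;\Z)$. We write $\doteq$ for equality up to a unit of $\Z_{(p)}$. We need the
following results.

\begin{itemize}
\item[(D1)] $[\EE,\EE]_*$ is the completed twisted group ring $\EE_*[[\GG]]$, see \cite{hov}.
\item[(D2)] For $i>0$ the group $H^{2i}(C;\EE_t)$ vanishes unless $2p$ divides $t$, and in that case it is a
one-dimensional vector space over $\F_{p^{p-1}}$. This is part of a computation of Hopkins and Miller, see
\cite{nav,hms}.
\item[(D3)] In the Adams--Novikov spectral sequence of $S$ the class $\beta_1$ is a permanent cycle, and
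$d_{2p-1}\beta_{p/p}\doteq\alpha_1\beta_1^p$. This is Toda's differential, see \cite{tod} and \cite[6.4]{r86}.
\item[(D4)] Let $\rho\colon\Ext^*_\Gamma(A)\to H^*(C;\EE_*)$ be the ring homomorphism given by restriction. In
$H^*(C;\EE_*/\mathfrak m)$ we have
$$\rho(\alpha_1)\doteq aw,\qquad\rho(\beta_1)\doteq bw^p,\qquad\rho(\beta_{p/p})\doteq bw^{p^2},$$
where $a$ generates $H^1(C;\F_p)$ and $w=t_1(g)$ is a unit of degree $q$. See \cite{r78} and \cite[6.4]{r86}.
\end{itemize}

By (D2) and (D4), reduction modulo $\mathfrak m$ is injective on $H^{2p}(C;\EE_{p^2q})$. So (D4) gives
\begin{equation}\label{kudo}
\rho(\beta_1^p)\doteq b^{p-1}\rho(\beta_{p/p}),\qquad\qquad
b^{p-1}\rho(\alpha_1\beta_1^p)\neq0\ \text{ in }H^{4p-1}(C;\EE_*).
\end{equation}
Together with (D3) this says that $d_{2p-1}$ cannot commute with multiplication by $b$. We will see that it would
have to do so in a model with $c=0$.

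Let $K$ be the summand of $\EE$ defined by averaging over the central subgroup
$\F_p^\times\subset\Z_p^\times\subset\GG$. Then $K_t=\EE_t$ if $q$ divides $t$, and $K_t=0$ otherwise. By (D1) the
groups $[K,K]_t$ also vanish unless $q$ divides $t$. The group $C$ acts on $K$ in the homotopy category, fixing the
unit $u\colon L\to K$. Let $B$ be the lens space of dimension $4p-1$, regarded as a skeleton of $BC$ with one cell in
each dimension.

\begin{lem}\label{action}
The action of $C$ on $\Phi u\colon X\to\Phi K$ in $\Ho\C$ is induced by a functor $B\to\C_{X/}$.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the space of automorphisms of $\Phi u$ in $\C_{X/}$. Evaluation at the unit $[K,K]_t\to K_t$ is
surjective. It has a section, given by scalar multiplication, which is equivariant for the conjugation action of $C$
on the source. It follows that $\pi_0\mathcal A$ is the group of homotopy classes of automorphisms of $K$ fixing $u$,
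and that for $t>0$ the $C$-module $\pi_t\mathcal A$ is a summand of $[K,K]_t$, hence of $\EE_t[[\GG]]$.

We must lift $B\to B\pi_0\mathcal A$ to $B\mathcal A$. The obstructions to lifting $BC\to B\pi_0\mathcal A$ along the
Postnikov tower lie in $H^{t+2}(C;\pi_t\mathcal A)$, and $t$ must be a positive multiple of $q$. Since $3q+2>4p-1$,
only $t=q$ and $t=2q$ matter for $B$. The $C$-module $\EE_t[[\GG]]$ is the limit of the profinite modules
$\EE_t[\GG/U]$, with $U$ open and normal. Each of these is a finite sum of copies of $\EE_t$ and of induced modules,
according to the orbits of $C$ acting by conjugation on $\GG/U$. Neither $q$ nor $2q$ is divisible by $2p$. So (D2)
shows that $H^{t+2}(C;\EE_t[[\GG]])=0$ for these two values of $t$.
\end{proof}

Put $K'=\map(X,\Phi K)$. For every spectrum $Z$ there is a natural isomorphism $[Z,K']\cong[GZ,K]$. In particular
$\pi_*K'=K_*$, with the usual action of $C$.

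\begin{lem}\label{bracket}
If $c=0$, then for all $x\in\pi_tK'$ the Toda bracket $\toda{x,\alpha_1,p}$ is zero in $\pi_{t+q}K'/p$.
\end{lem}

\begin{proof}
Let $C\alpha_1$ be the cofiber of $\alpha_1$, and let $j\colon S^q\to C\alpha_1$ have degree $p$ on the top cell. Up
to sign the bracket is represented by $\bar x\circ Gj$, where $\bar x\colon\Sigma^tG(C\alpha_1)\to K$ extends $x$. It
is therefore enough to show that the Hurewicz image of $Gj$ in $\EE_qG(C\alpha_1)$ is divisible by $p$.

The image of $j$ in $\pi_q(C\alpha_1/p)$ vanishes on the top cell, so it comes from $\pi_q(S/p)=\F_p\cdot\tilde v$.
Thus it suffices that $G\tilde v$ is zero in $\EE$-homology. It is zero in $E$-homology, because $c=0$. By (C2), its
image in $BP$-homology is then $I_{n+1}$-power torsion. Such modules are killed by $\EE_*\otimes_A-$, since
$v_{p-1}\in I_{n+1}$ is a unit in $\EE_*$. As $\EE$ is Landweber exact, the claim follows.
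\end{proof}

By Lemma \ref{action}, $K'$ is the fiber of a local system of spectra on $B$. Its spectrum of sections has a twisted
Atiyah--Hirzebruch spectral sequence
\begin{equation}\label{ahss}
E_2^{s,t}=H^s(B;K_t).
\end{equation}
For degree reasons the first possible differential is $d_{2p-1}$.

\begin{lem}\label{linear}
If $c=0$, then $d_{2p-1}$ in (\ref{ahss}) commutes with multiplication by $b$.
\end{lem}

\begin{proof}
Put $U=K_t$ and $V=K_{t+q}$, which are torsion free. The differential is induced by the $k$-invariant
$\kappa\colon HU\to\Sigma^{q+1}HV$, a map of local systems of spectra on $B$. It suffices to show that $\kappa$ is
$H\Z$-linear. Let $D$ be the fiber of the action map $H\Z\wedge HU\to HU$. We have a fiber sequence of local systems
$$\map_{H\Z}(HU,HV)\To\map(HU,HV)\To\map_{H\Z}(D,HV).$$
The first nonzero homotopy group of $D$ is $U/p$, in degree $q$, and the next lies in degree $2q$. So the homotopy of
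the last term vanishes above degree $-q-1$, and in that degree it is $\Ext_\Z(U/p,V)=\Hom(U,V/p)$. The obstruction to
linearity of $\kappa$ therefore lies in
$$H^0(B;\Hom(U,V/p))\subset\Hom(U,V/p),$$
and it can be computed at one point of $B$. There $\kappa$ is the Bockstein of $P^1$ with a coefficient homomorphism
$U\to V/p$. As $P^1$ detects $\alpha_1$, this homomorphism is a unit multiple of $x\mapsto\toda{x,\alpha_1,p}$. It
vanishes by Lemma \ref{bracket}.
\end{proof}

\begin{prop}\label{odd}
If $p$ is odd and $n\geq p-1$, then every model has $c\neq0$.
\end{prop}

\begin{proof}
Let $T\in\C$ be the limit over $B$ of the local system with fiber $\Phi K$ given by Lemma \ref{action}. It comes with
a map $X\to T$ lifting $\Phi u$. The skeleta of $B$ filter $T$ with layers $\Sigma^{-s}\Phi K$, $0\leq s\leq4p-1$, and
the resulting spectral sequence for $[X,T]_*$ is (\ref{ahss}). Applying $\Phi^{-1}$ to the triangles of this
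filtration, we obtain a tower in $\Ho\Sp_n$ with the same spectral sequence, and a map $S\to\Phi^{-1}T$ lifting the
unit of $K$. The complex formed by the layers of the tower is
\begin{equation}\label{complex}
K\xrightarrow{\;g-1\;}K\xrightarrow{\;1+g+\dots+g^{p-1}\;}K\xrightarrow{\;g-1\;}\cdots\xrightarrow{\;g-1\;}K.
\end{equation}

The spectrum $K$ is a retract of $BP\wedge K$. The comparison theorem for Adams resolutions \cite[\S1]{mil} therefore
extends $S\to\Phi^{-1}T$ to a map from the $BP$-Adams tower of $S$. This gives a map from the Adams--Novikov spectral
sequence to (\ref{ahss}). On $E_1$-terms it is induced by a chain map in $\Ho\Sp$ from the standard $BP$-resolution of
$S$ to (\ref{complex}) which extends the unit, and such a chain map is unique up to chain homotopy. So the map of
$E_2$-terms does not depend on the model. It is $\rho$, followed by restriction from $BC$ to $B$, and this restriction
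is injective in cohomological degrees $\leq4p-1$.

Suppose that $c=0$. Then (D3), (\ref{kudo}) and Lemma \ref{linear} give, in $H^{4p-1}(B;K_*)$,
$$0=d_{2p-1}\rho(\beta_1^p)\doteq d_{2p-1}\bigl(b^{p-1}\rho(\beta_{p/p})\bigr)
=b^{p-1}d_{2p-1}\rho(\beta_{p/p})\doteq b^{p-1}\rho(\alpha_1\beta_1^p)\neq0,$$
a contradiction.
\end{proof}

\end{document}
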